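\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{conjecture}[subsubsection]{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Zbar}{\overline{\mathbb Z}}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
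\newcommand{\OO}{\mathscr O}
\newcommand{\s}{\mathfrak s}
\newcommand{\Sh}{\widehat S}
\newcommand{\git}{/\!\!/}

\title[Integral points on large components of Betti moduli]{Density of integral points on large components of Betti moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Coccia and Litt conjecture that integral points are potentially dense in the relative $G$-character varieties of any smooth quasi-projective variety $Y$, for any Chevalley group $G$. We prove this for every component with simple generic monodromy whose dimension exceeds $6(\dim G)^3$. On an arbitrary component which has one ($S$-)integral point, we show that the ($S$-)integral points over a single number field have Zariski closure of codimension at most $6(\dim G)^3$. A Hodge index inequality reduces the problem to orbicurves, where we construct one integral point and move it by twist flows.
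\end{abstract}

\maketitle

\section{Introduction}

\subsection{Conjecture and main results}
Let $Y$ be a smooth connected quasi-projective variety over $\CC$. Write it as the complement of a simple normal crossings divisor $D_1\cup\dots\cup D_r$ in a smooth projective variety $\overline Y$, and let $\gamma_i\in\pi_1(Y)$ be a meridian of $D_i$. For a Chevalley (that is, split reductive) group $G$ over $\mathbb Z$, the \emph{character variety} of $Y$ is the affine $\mathbb Z$-scheme
\[
X_G(Y)=\Hom(\pi_1(Y),G)\git G .
\]
Let $\underline C=(C_1,\dots,C_r)$ be a tuple of points of the adjoint quotient $G\git G$. The \emph{relative character variety} $X_{G,\underline C}(Y)$ is the locus where $\rho(\gamma_i)$ lies over $C_i$ for all $i$.

\begin{conjecture}[{Coccia--Litt \cite[Conjecture 1.1.1]{CL}}]\label{conj}
If $\underline C\in(G\git G)(\Zbar)^r$, then there is a number field $L$ such that the $\OO_L$-points of $X_{G,\underline C}(Y)$ are Zariski dense in $X_{G,\underline C}(Y)_{\Qbar}$.
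\end{conjecture}

Coccia and Litt prove this for $\SL_2$ and $\PGL_2$. Our main result applies to all $G$, $Y$ and $\underline C$. The \emph{generic monodromy group} of an irreducible component is the Zariski closure of the image of the semisimple representation at its geometric generic point.

\begin{theorem}\label{thm:main}
Let $G$ be a Chevalley group, let $\underline C\in(G\git G)(\Zbar)^r$, and let $Z$ be an irreducible component of $X_{G,\underline C}(Y)_{\Qbar}$. Put $c(G)=6(\dim G)^3$.
\begin{enumerate}
\item Suppose that the generic monodromy group of $Z$ has simple Lie algebra and that $\dim Z>c(G)$. Then the $\OO_L$-points are Zariski dense in $Z$ for some number field $L$.
\item Let $Z$ be arbitrary, and let $\nu\geq 1$ be an integer such that $Z$ contains a $\Zbar[1/\nu]$-point. Then for some number field $L$, the Zariski closure of the $\OO_L[1/\nu]$-points of $Z$ has dimension at least $\dim Z-c(G)$.
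\end{enumerate}
\end{theorem}

The constant does not depend on $Y$ or $\underline C$, whereas $\dim Z$ is unbounded. An integer $\nu$ as in (2) always exists. One may take $\nu=1$ if, for instance, $Z$ contains a local system of geometric origin.

We do not prove Conjecture \ref{conj} in full. The theorem says nothing about components of small dimension, and in particular nothing about rigid local systems; see Remark \ref{rem:left}.

In rank two, the reduction to curves rests on the classification theorems of Corlette--Simpson and Loray--Pereira--Touzet \cite{CS,LPT}. We prove the following substitute in arbitrary rank. By the Lefschetz theorem, the case of surfaces is all that is needed.

\begin{theorem}\label{thm:intro-factor}
Let $Y$ be a smooth quasi-projective surface, $G$ a simple adjoint group, and $\underline C\in (G\git G)(\CC)^r$ arbitrary. Let $Z$ be a component of $X_{G,\underline C}(Y)$ with $\dim Z>3\dim G$. Then every Zariski-dense representation in $Z$ factors through an orbicurve.
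\end{theorem}

This follows from Theorem \ref{thm:factor}. The idea is that the tangent vectors to $Z$ are unobstructed, so their brackets vanish in cohomology. When there are many of them, this is compatible with the Hodge index theorem only if their harmonic representatives all vanish along a foliation. We then show that the leaves are algebraic.

On an orbicurve one has to prescribe arbitrary conjugacy classes, and not only their images in $G\git G$. One also has to allow disconnected groups. Potential density in this setting is Theorem \ref{thm:curves}.

\subsection{Motivation and related work}
For isolated points, Conjecture \ref{conj} is Simpson's integrality conjecture \cite{Sim}, which is known for cohomologically rigid local systems \cite{EG,KP}. De Jong and Esnault \cite{dJE} produce $\ell$-adic integral points on character varieties in general. In positive dimension the conjecture is in line with Campana's predictions for $S$-integral points \cite{Cam}, and a weak form of it is an input to the work of Lam and Litt on $p$-curvature \cite{LL}.

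The closest earlier results are \cite{CL}, for rank two and any $Y$, and the preprint \cite{OAI}, for $\SL_d$ on curves with prescribed quasi-unipotent classes. We follow the plan of \cite{CL}: reduce to curves, construct one integral point, and spread it around. We replace their Dehn twists by Goldman's twist flows \cite{Gol86}. To find the first point we use Rumely's local-global principle \cite{Rum}.

Katzarkov and Zuo showed that non-rigid Zariski-dense representations factor through varieties of dimension at most the rank of $G$ \cite{Kat,Zuo}; see \cite{CDY} for the open case. Theorem \ref{thm:intro-factor} is closer in spirit to the Castelnuovo--de Franchis theorem. Its proof uses the quadratic obstruction of Goldman--Millson \cite{GM}, Simpson's K\"ahler identities \cite{Sim}, and Mochizuki's norm estimates \cite{Moc02}. The passage from quasi-unipotent to arbitrary $\underline C$ adapts an argument of Esnault and Kerz \cite{EK}.

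\section{Notation}\label{sec:notation}

\begin{itemize}
\item $\s$ is a simple Lie algebra of dimension $n\geq3$, with Killing form $\kappa$. From now on $S$ is the corresponding simply connected Chevalley group, and $\Sh=S\rtimes\operatorname{Out}(\s)$ is its extension by pinned automorphisms. In characteristic zero, $\Ad\colon\Sh\to\Aut(\s)$ is finite \'etale and surjective.
\item A representation into $\Sh$ or $\Aut(\s)$ is \emph{dense} if the Zariski closure of its image contains the identity component. In characteristic zero this is an open condition; see e.g.\ \cite[Proposition 3.4]{BB}.
\item An element of $\pi_1(Y)$ is \emph{peripheral} if it is conjugate to a meridian of a boundary component in some normal crossings compactification. It is then a product of commuting conjugates of the $\gamma_i$. Up to taking powers, the peripheral elements of $Y$ and of a finite \'etale cover of $Y$ are the same.
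\item Let $H$ be reductive. An irreducible subvariety of $\Hom(\pi_1(Y),H)$ is \emph{isospectral} if the eigenvalues of each peripheral element, in a faithful representation of $H$, are constant on it. It suffices to test the $\gamma_i$, and any representation of $H$ with finite kernel may be used.
\item A surjection $f\colon Y\to B$ onto a smooth curve, with connected general fiber $F$, has an orbifold base $\mathcal B$ recording the multiple fibers. The sequence $\pi_1(F)\to\pi_1(Y)\to\pi_1(\mathcal B)\to1$ is exact \cite{CKO}. A representation \emph{factors through an orbicurve} if it is trivial on $\pi_1(F)$ for some such $f$.
\end{itemize}

\section{Dynamics on relative representation varieties}\label{sec:dynamics}

\subsection{Geometry of relative representation varieties}\label{subsec:setup}
We work over $\Qbar$. Fix $g,k\geq0$ and put $s=g+k$. For $i\le g$, let $M_i$ be a product of two connected components of $\Sh$, and let $\mu_i\colon M_i\to\Sh$ be the commutator map. For $g<i\le s$, let $M_i\subset \Sh$ be an $S$-conjugacy class of positive dimension, and let $\mu_i$ be the inclusion. Fix $z$ in the center of $S$, and set
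\[
R=\{x\in M_1\times\dots\times M_s \mid \mu_1(x_1)\cdots\mu_s(x_s)=z\}.
\]
Let $\Sigma$ be a surface of genus $g$ with $k+1$ punctures. The points of $R$ are representations $\pi_1(\Sigma)\to\Sh$ with monodromy $z^{-1}$ at the last puncture.

A \emph{run} is a set $I$ of consecutive indices. For a run $I$ we write $\mu_I$ for the ordered product map on $M_I=\prod_{i\in I}M_i$. \emph{In \S\ref{sec:dynamics} and \S\ref{sec:construction} we assume that $s\geq3n^2$, and we fix an irreducible component $R_0$ of $R$ containing a dense representation.}

\begin{lemma}\label{lem:growth}
Over an algebraically closed field of any characteristic, let $B_1,\dots,B_n\subset\Sh$ be irreducible constructible sets of positive dimension which are stable under $S$-conjugation. Then $B_1\cdots B_n$ is dense in a connected component of $\Sh$.
\end{lemma}
\begin{proof}
Let $A$ be closed and irreducible, and suppose that $\dim\overline{AB_i}=\dim A$. Then $Ab=Ab'$ for all $b,b'\in B_i$. The group generated by $B_iB_i^{-1}$ is a nontrivial connected normal subgroup of $S$, so it is $S$. Thus $A$ is a component. Hence the dimension of $B_1\cdots B_i$ increases strictly until it equals $n$.
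\end{proof}

The commutator map on a product of two components is non-constant in every characteristic, since otherwise $S$ would centralize a whole component. Therefore $\mu_I$ is dominant onto a component whenever $I$ is a run of length at least $n$.

\begin{lemma}\label{lem:dominant}
For every run $I$ of length at least $n$, the projection $R_0\to M_{I^c}$ is dominant.
\end{lemma}
\begin{proof}
At $x\in R$, let $\mathfrak z_i\subset\s$ be the subspace fixed by the entries of $x_i$, and put $p_i=\mu_1(x_1)\cdots\mu_{i-1}(x_{i-1})$. After right translation, the derivative of $\mu_1\cdots\mu_s$ in the $i$-th factor has image $\Ad(p_i)\mathfrak z_i^\perp$ (see \cite{Gol84}). By induction on $i$ we have $\bigcap\Ad(p_i)\mathfrak z_i=\bigcap\mathfrak z_i$. So if $x$ has no invariants in $\s$, these images span $\s$, and $R$ is smooth at $x$.

Take $x\in R_0$ dense. The images indexed by some set $I_0$ of at most $n$ indices already span $\s$. Then $R\to M_{I_0^c}$ is smooth at $x$, so $R_0$ dominates $M_{I_0^c}$.

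Now suppose that $R_0$ dominates $M_{I_1^c}$, and that $I$ is a run of length $n$ disjoint from $I_1$. By generic smoothness, $d\mu_I$ is surjective at a general point of $R_0$. Hence $R_0$ dominates $M_{I^c}$. Since $s\geq3n^2$, some run of length $n$ avoids $I_0$, and any two runs of length $n$ are disjoint from a third. The lemma follows.
\end{proof}

\subsection{Twist flows}
View $\Sigma$ as a disc with bands attached along $s$ successive boundary arcs, two bands for each $i\le g$ and one for each $i>g$. Orient the loop through each band from its first end to its second. These loops are the standard generators of $\pi_1(\Sigma)$ or their inverses. An \emph{ordered word} is a product of such loops with strictly increasing indices, and we allow the empty word. Every non-empty ordered word is represented by a simple closed curve.

Fix three disjoint runs $I_1<I_2<I_3$ of length $n^2$. Let $A_j$ be the span, in the group algebra, of the ordered words with indices in $I_j$.

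\begin{definition}
A point $\rho\in R$ is \emph{good} if $\Ad\rho$ maps each of $A_1,A_2,A_3$ onto $\End(\s)$.
\end{definition}

A good point has no invariants in $\s$, so it is a smooth point of $R$.

\begin{lemma}\label{lem:good}
The good points form a dense open subset of $R_0$.
\end{lemma}
\begin{proof}
Let $A\subsetneq\End(\s)$ be a subspace containing $1$, and let $w$ be a loop of index $i$. As $x_i$ varies, the values $x_i(w)$ generate a group containing $S$. By Burnside's theorem $A$ is not stable under right multiplication by $\Ad S$. So $A+A\Ad x_i(w)\neq A$ for some $x_i$. Applying this $n^2$ times, we see that the ordered words span $\End(\s)$ on a non-empty open subset of $M_{I_j}$. By Lemma \ref{lem:dominant}, $R_0$ dominates each $M_{I_j}$.
\end{proof}

\begin{lemma}\label{lem:simple-curves}
Let $\rho$ be good, and let $\xi\in Z^1(\pi_1(\Sigma),\s)$ restrict to a coboundary on every simple closed curve. Then $\xi$ is a coboundary.
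\end{lemma}
\begin{proof}
Put $\phi=\Ad\rho$. Let $\phi+\epsilon\dot\phi$ be the first-order deformation given by $\xi$, extended linearly to the group algebra. It does not change the trace of any ordered word. So for $u\in A_i$ and $v\in A_j$ with $i\ne j$,
\begin{equation}\label{eq:pair}
\tr\big(\dot\phi(u)\phi(v)\big)+\tr\big(\phi(u)\dot\phi(v)\big)=0 .
\end{equation}
In particular $\phi(u)=0$ implies $\dot\phi(u)=0$. Thus $\dot\phi=\delta_i\circ\phi$ on $A_i$, for a linear endomorphism $\delta_i$ of $\End(\s)$. By \eqref{eq:pair}, $\delta_i$ is minus the transpose of $\delta_j$ for the trace form. As there are three runs, all the $\delta_i$ are equal to one skew operator $\delta$.

Taking traces on $A_1A_2A_3$ now gives
\[
\tr\big(\delta(a)bc+a\delta(b)c+ab\delta(c)\big)=0\qquad\text{for all }a,b,c\in\End(\s).
\]
So $\delta$ is a derivation of $\End(\s)$, and hence is inner. Finally, \eqref{eq:pair} also holds when $u$ is any one of our loops and $I_j$ does not contain its index. This gives $\dot\phi(u)=\delta(\phi(u))$ on a set of generators. Thus $\xi$ is a coboundary in $\End(\s)$, and therefore in its direct summand $\s$.
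\end{proof}

Let $\gamma$ be a simple closed curve, and let $S_\gamma$ be the identity component of the centralizer of $\rho(\gamma)$ in $S$. For $h\in S_\gamma$, cut the local system along $\gamma$ and reglue it by $h$. The values of the resulting representation $\rho^h$ are words in $h$ and the values of $\rho$. Since $S_\gamma$ is connected, $h\mapsto\rho^h$ is a morphism $S_\gamma\to R$.

\begin{lemma}\label{lem:span}
At a good point $\rho$, the space $T_\rho R$ is spanned by the tangent spaces to the conjugation orbit and to the twists $\rho^h$ along simple closed curves.
\end{lemma}
\begin{proof}
The quotient of $T_\rho R$ by the coboundaries is the image of $H^1_c(\Sigma,\s)\to H^1(\Sigma,\s)$. It is self-dual by Poincar\'e duality. The twist in the direction $v\in\s^{\rho(\gamma)}$ pairs with a cocycle $\xi$ to give $\pm\kappa(v,\xi(\gamma))$ \cite{Gol86}. If this vanishes for all $v$, then $\xi(\gamma)\in(1-\Ad\rho(\gamma))\s$. So a class orthogonal to all twists is zero, by Lemma \ref{lem:simple-curves}.
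\end{proof}

\begin{proposition}\label{prop:spread}
Let $K$ be a totally imaginary number field of degree at least $4$. If $R_0$ contains one good representation with values in $\Sh(\OO_K)$, then the representations with values in $\Sh(\OO_K)$ are Zariski dense in $R_0$.
\end{proposition}
\begin{proof}
First, arithmetic subgroups are Zariski dense in every connected linear $K$-group. For a torus $T$, Dirichlet's theorem says that their rank is $\frac12[K:\mathbb Q]\dim T-\operatorname{rank}_KT$. This number is additive in exact sequences and is positive if $T\neq1$. So no subgroup of finite index lies in a proper $K$-subtorus. The claim is clear for unipotent groups, and a general group is generated by its unipotent radical and its $K$-tori.

Let $V\subset R_0$ be the closure of the set of $\Sh(\OO_K)$-valued points. One of these points, $\rho$, is both good and a smooth point of $V$. Its conjugates by $S(\OO_K)$ and its twists by $S_\gamma\cap S(\OO_K)$ are again $\Sh(\OO_K)$-valued. By the previous paragraph, $V$ contains all conjugates and all twists of $\rho$. Lemma \ref{lem:span} gives $T_\rho V=T_\rho R_0$, so $V=R_0$.
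\end{proof}

\section{Construction of integral representations}\label{sec:construction}

We keep the notation of \S\ref{subsec:setup}. We assume in addition that the classes $M_i$, $i>g$, act on $\s$ with eigenvalues that are algebraic units.

\subsection{Local solutions}
Fix an embedding $\Qbar\subset\Qbar_p$.

\begin{lemma}\label{lem:class}
Each class $M_i$ contains an element of $\Sh(\Zbar_p)$ whose reduction is not centralized by $S$.
\end{lemma}
\begin{proof}
Every automorphism of $S$ preserves a Borel subgroup. So the class contains an element $ut\varepsilon$, where $UT$ is the standard Borel subgroup, $u\in U$, $t\in T$, and $\varepsilon$ is pinned. After conjugating by $T$ we may assume that $t$ commutes with $\varepsilon$. If $\varepsilon^e=1$, then $(ut\varepsilon)^e\in Ut^e$. Hence the roots take unit values on $t$, and $t\in T(\Zbar_p)$.

If $\varepsilon=1$ we may assume $u\ne1$, since the class is not central. Conjugating by $\lambda(y)$, where $\lambda$ is the sum of the positive coroots, multiplies the root coordinates of $u$ by positive powers of $y$. Choose $y\in\Qbar_p^\times$ so that $u$ becomes integral, with nontrivial reduction if $u\neq1$. The reduction of $ut\varepsilon$ is then either outer or an element of $UT\setminus T$.
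\end{proof}

Put $I=\{1,\dots,n\}$ and $I'=\{n+1,\dots,2n\}$. Let $P$ and $P'$ be the components of $\Sh$ containing the images of $\mu_I$ and $\mu_{I'}$.

\begin{lemma}\label{lem:local}
Every $\Zbar_p$-point of $PP'$ is the image under $\mu_{I\cup I'}$ of a tuple with entries in $\Sh(\Zbar_p)$.
\end{lemma}
\begin{proof}
Parametrize each class by $S$, by conjugating the element of Lemma \ref{lem:class}. Then $\mu_I$ becomes a morphism to $P$ from a smooth scheme over a finite extension of $\mathbb Z_p$. It is dominant on special fibers, by Lemma \ref{lem:growth}. By generic flatness and the fiberwise criterion, it is flat and surjective over a dense open subset $O$ of $P_{\overline{\mathbb F}_p}$. So every $\Zbar_p$-point of $P$ which reduces into $O$ lifts. Define $O'$ in the same way for $I'$. Given $h\in PP'(\Zbar_p)$, choose $y\in P(\Zbar_p)$ reducing into $O\cap\bar h\,O'^{-1}$, and lift $y$ and $y^{-1}h$.
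\end{proof}

\subsection{A global solution}
The next lemma lets us place the local solutions on the given component $R_0$.

\begin{lemma}\label{lem:irreducible}
The general fiber of $\mu_{I\cup I'}$ is irreducible.
\end{lemma}
\begin{proof}
Over a dense open subset $P_0\subset P$, the map $\mu_I$ is a smooth map with irreducible fibers followed by a connected finite \'etale cover. The same holds for $\mu_{I'}$ over some $P_0'\subset P'$. The fiber over $h$ is $M_I\times_PM_{I'}$, where $P'$ is identified with $P$ by $y\mapsto hy^{-1}$. For general $h$, the part of this fiber lying over $P_0\cap hP_0'^{-1}$ is dense in it.

Also, for general $h$, the branch divisors in $P$ of the two covers have no common component. So the intersection of their Galois closures is unramified in codimension one. It is trivial, because $P\cong S$ is smooth and simply connected. The two covers are therefore linearly disjoint, and the fiber product is irreducible.
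\end{proof}

\begin{proposition}\label{prop:point}
The component $R_0$ contains a good representation with values in $\Sh(\Zbar)$.
\end{proposition}
\begin{proof}
Let $I''$ be the complement of $I\cup I'$. The fiber of $R\to M_{I''}$ over $x''$ is the fiber of $\mu_{I\cup I'}$ over $z\mu_{I''}(x'')^{-1}$. For general $x''$ it is irreducible by Lemma \ref{lem:irreducible}, so it lies in $R_0$ by Lemma \ref{lem:dominant}. Tuples with entries in $\Sh(\Zbar_p)$ are Zariski dense in $M_{I''}$, by Lemma \ref{lem:class}. Lemma \ref{lem:local} now shows that $R_0$ has a point with entries in $\Sh(\Zbar_p)$. This holds for every $p$ and every embedding $\Qbar\subset\Qbar_p$.

Let $K$ be a field of definition of $R_0$, and let $\mathscr R$ be the closure of $R_0$ in $\Sh^{2g+k}_{\OO_K}$. We have shown that all fibers of $\mathscr R$ are non-empty, so they have dimension $\dim R_0$. They remain non-empty after we remove the closure of the locus of points that are not good, which has smaller fiber dimension. Rumely's theorem \cite{Rum,MB} states that an integral separated scheme of finite type, surjective over $\OO_K$ and with geometrically irreducible generic fiber, has a $\Zbar$-point. This gives the result.
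\end{proof}

\section{Proof of potential density for curves}

\begin{theorem}\label{thm:curves}
Let $\Sigma'$ be a closed or punctured orientable surface, and let $\tau\colon\pi_1(\Sigma')\to\Aut(\s)(\CC)$ be a dense representation whose eigenvalues at the punctures are algebraic units. Let $R_\tau$ be the irreducible component through $\tau$ of the variety of representations with the same conjugacy classes at the punctures. Then $R_\tau$ is defined over $\Qbar$. If $\dim R_\tau\geq6n^3$, then for some number field $K$ the representations with values in $\Ad\Sh(\OO_K)$ are Zariski dense in $R_\tau$.
\end{theorem}
\begin{proof}
Only finitely many conjugacy classes have given eigenvalues. So the classes, and hence $R_\tau$, are defined over $\Qbar$. Fill in the punctures with trivial monodromy, leaving a surface of genus $g$ with $k$ punctures. Since $\dim R_\tau\le2n(g+k)$, we have $g+k\geq3n^2$.

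Lift the images of the standard generators to $\Sh$. The relation then holds up to an element $z$ of the center of $S$, so we obtain a dense point of a variety $R$ as in \S\ref{subsec:setup}. The component $R_0$ through this point surjects onto $R_\tau$, because $\Ad$ is finite \'etale. Apply Proposition \ref{prop:point}, enlarge the field so that it is totally imaginary of degree at least $4$, and apply Proposition \ref{prop:spread}.
\end{proof}

\section{Factorization through orbicurves}

In this section $Y$ is a surface. Dense representations have closed orbits of dimension $n$, so the following implies Theorem \ref{thm:intro-factor}.

\begin{theorem}\label{thm:factor}
Let $R\subset\Hom(\pi_1(Y),\Aut(\s))_\CC$ be isospectral, with $\dim R>4n$. Then every dense $\rho\in R$ factors through an orbicurve.
\end{theorem}

The main case is the following, which we prove in \S\S\ref{subsec:harmonic}--\ref{subsec:leaves}.

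\begin{proposition}\label{prop:unipotent}
Let $\{\rho_t\}$ be an irreducible algebraic family of dense representations $\pi_1(Y)\to\Aut(\s)^\circ$ which send peripheral elements to unipotents. Suppose that at a general member $\rho$, the classes $\partial\rho/\partial t_i$ span a subspace of $H^1(Y,\s_\rho)$ of dimension greater than $3n$. Then $\rho$ factors through an orbicurve.
\end{proposition}

\subsection{Harmonic bundles}\label{subsec:harmonic}
Write local equations of the boundary as $e^{2\pi i(x_j+iy_j)}$. Fix a K\"ahler metric $\omega$ of Poincar\'e type on $Y$, modelled on $(dx_j^2+dy_j^2)/y_j^2$ in these variables. It is complete and has finite volume, and its local universal covers have bounded geometry. All norms are taken with respect to $\omega$.

Let $(E,\DD)$ be the flat bundle of Lie algebras attached to $\rho$, and put $b=-\kappa$. For a nilpotent $N\in\s$, let $W(N)$ be its weight filtration on $\s$. Thus $N\in W_{-2}(N)$, and $W_0(N)$ is the stabilizer of the filtration and contains the centralizer of $N$. We use the following known results. Existence is due to Corlette, Jost--Zuo and Mochizuki \cite{JZ,Moc07}, and the estimates to Simpson and Mochizuki \cite{Moc02}.

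\begin{theorem}\label{thm:mochizuki}
The bundle $E$ has a pluriharmonic metric $b(\cdot,\sigma\,\cdot)$, where $\sigma$ is a real-analytic family of conjugations defining compact real forms. Write $\DD=\nabla+\Psi$ with $\nabla$ unitary and $\Psi$ self-adjoint. Then $\Psi$ is bounded. Let $N_j$ be the logarithms of the local monodromies. For bounded $x_j$, multivalued flat sections $v$ satisfy the following.
\begin{enumerate}
\item Near a smooth point of the boundary, $|v|^2=O(y_1^a)$ for $v\in W_a(N_1)$.
\item Near a crossing, $N_1,N_2\in W_{-2}(N_1+N_2)$. On the sector $y_2<2y_1$,
\[
|v|^2=O\big((y_1/y_2)^a\,y_2^{a'}\big)\qquad\text{for }v\in W_a(N_1)\cap W_{a'}(N_1+N_2).
\]
\end{enumerate}
\end{theorem}

As in \cite{Sim}, write $\DD=\DD'+\DD''$ with $\DD''=\nabla^{0,1}+\Psi^{1,0}$. These operators satisfy the K\"ahler identities. Call a form \emph{biclosed} if both $\DD'$ and $\DD''$ kill it. By completeness, $L^2$ harmonic forms are biclosed.

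Extend $\sigma$ antilinearly to forms with values in tensor powers of $E$. For a form $\xi$ of type $(p,q)$, put $J\xi=i^{p-q}\sigma\xi$. Then $J$ is multiplicative, and $J^2=-1$ on $1$-forms. Since $\sigma$ commutes with $\nabla$ and anticommutes with $\Psi$, the operator $J$ exchanges $\DD'$ and $\DD''$ up to scalars. So $J$ preserves biclosed forms.

\subsection{Harmonic tangent vectors}
We will integrate products of four tangent vectors, so we need representatives in $L^4$. Take local coordinates $t$ on the family, centered at the general member $\rho$.

\begin{lemma}\label{lem:bounded}
The classes $\partial\rho/\partial t_i$ are represented by bounded smooth closed forms $a_i$ such that each $[a_i\wedge a_j]$ is $\DD$ of a bounded smooth form.
\end{lemma}
\begin{proof}
Cover $Y$ by finitely many charts $U$ of three kinds: relatively compact balls, products $\Delta^*\times\Delta$ away from the crossings, and the two sectors $y_2<2y_1$ and $y_1<2y_2$ at each crossing. There is a subordinate partition of unity with bounded differentials. On each chart, trivialize the flat bundle of $\rho_t$, holomorphically in $t$, so that its connection is $d+\sum N_j(t)\,dx_j$.

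The group $S$ has finitely many orbits on pairs of weight filtrations, by the Bruhat decomposition. Since $\rho$ is general, these orbits do not vary with $t$. So after conjugating each trivialization by a holomorphic function of $t$, we may assume that the filtrations appearing in Theorem \ref{thm:mochizuki} for that chart are independent of $t$.

The trivialization identifies all the bundles with $E$ over $U$. The connection becomes $\DD+a_U(t)$, where
\[
a_U(t)=\sum_j\big(N_j(t)-N_j(0)\big)\,dx_j .
\]
On the sector $y_2<2y_1$, both $N_j(t)$ lie in $W_{-2}(N_1+N_2)$. Moreover $N_1(t)\in W_{-2}(N_1)$ and $N_2(t)\in W_0(N_1)$. Hence the Taylor coefficients of $N_j(t)$ have norm $O(1/y_j)$, while $|dx_j|=O(y_j)$. The other charts are handled in the same way. Thus the Taylor coefficients of $a_U(t)$ are bounded.

On an overlap, the two identifications differ by a gauge transformation $\exp f_{UV}(t)$ with $f_{UV}(0)=0$. In our trivializations the Taylor coefficients of $f_{UV}$ are bounded $\s$-valued functions, since the flat bundles and their trivializations extend to the real oriented blow-up of $\overline Y$. The gauge transformation respects the weight filtrations of the local monodromy. So these coefficients lie in $W_0(N_j)$ on an overlap along $D_j$, and in $W_0(N_1+N_2)$ on the overlap of two sectors. By Theorem \ref{thm:mochizuki} they are bounded sections of $E$. The gauge relation between $a_U$ and $a_V$ shows that the coefficients of $\DD f_{UV}$ are bounded too.

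The sections $f$ with $f$ and $\DD f$ bounded are stable under brackets and under multiplication by the partition of unity. So we can trivialize the cocycle $\exp f_{UV}$ by such sections, order by order in $t$. Modulo cubic terms, the family is then given by a global connection $\DD+\sum t_ia_i+\sum t_it_ja_{ij}$ with bounded coefficients. Its flatness is the assertion of the lemma.
\end{proof}

\begin{lemma}\label{lem:harmonic}
Let $a$ be a bounded smooth closed $E$-valued $1$-form. There is a smooth section $F$, with $F$ and $\DD F$ in $L^p$ for all $p<\infty$, such that $a+\DD F$ is biclosed.
\end{lemma}
\begin{proof}
Hardy's inequality in the variables $y_j$ gives a compact set $Y_0\subset Y$ such that
\begin{equation}\label{eq:hardy}
\int_Y\varphi^2\le C\int_Y|d\varphi|^2+C\int_{Y_0}\varphi^2\qquad\text{for all real }\varphi\in W^{1,2}(Y).
\end{equation}
Since the metric on $E$ is harmonic, $\DD^*\DD=\nabla^*\nabla+\Psi^*\Psi$ on sections. The bundle $E$ has no nonzero flat section. So \eqref{eq:hardy}, Kato's inequality and Rellich's theorem give $\|F\|_2\le C\|\DD F\|_2$ on $W^{1,2}$. Hence there is $F\in W^{1,2}$ with $\DD^*(a+\DD F)=0$. It is smooth, and $a+\DD F$ is $L^2$ harmonic, hence biclosed.

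Fix $q\geq1$, and put $w=\min(|F|,l)$ for $l>0$. Test the equation against $w^{2q}F$. As $a$ and $\Psi$ are bounded, we get
\[
\int w^{2q}|\nabla F|^2\le C\int w^{2q}\big(|\nabla F|+|F|\big),
\]
with $C$ independent of $l$. So the left side is at most $C\int w^{2q}(1+|F|)$. Applying \eqref{eq:hardy} to $w^q|F|$ gives
\[
\int w^{2q}|F|^2\le C\int w^{2q}(1+|F|)+C .
\]
Where $|F|$ is large, the integrand on the right is absorbed by the left, and the rest of $Y$ has finite volume. Letting $l\to\infty$ gives $F\in L^{2q+2}$.

Finally, on small balls of a fixed radius in the local universal covers, the metric on $E$ is uniformly Lipschitz in a suitable flat frame, because $\Psi$ is bounded. The interior $W^{1,p}$ estimate for $\DD^*\DD F=-\DD^*a$ is therefore uniform. It gives $\|\DD F\|_p\le C(\|F\|_p+\|a\|_p)$.
\end{proof}

Let $\mathcal H$ be the span of the forms $a_i+\DD F_i$ obtained from the two lemmas. It has dimension $m>3n$, and it consists of biclosed forms in $L^4$. By Lemma \ref{lem:bounded} and the Leibniz rule,
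\begin{equation}\label{eq:exact}
[\alpha\wedge\alpha']\text{ is $\DD$ of a smooth $L^2$ form, for all }\alpha,\alpha'\in\mathcal H .
\end{equation}

\subsection{A Hodge index inequality}
We also write $b$ for the induced bilinear forms on $E\otimes E$ and on the trivial bundle $\CC$. For $L^2$ forms of degree two with values in either bundle, define a Hermitian form
\[
Q(\xi,\xi')=\int_Yb(\xi\wedge J\xi'),\qquad Q(\xi)=Q(\xi,\xi).
\]
Write $\xi=\xi_\omega+\xi_{\rm prim}$, with $\xi_\omega$ a multiple of $\omega$ and $\xi_{\rm prim}\wedge\omega=0$. Then $Q(\xi)=\|\xi_\omega\|^2-\|\xi_{\rm prim}\|^2$. The next lemma is the form of the Hodge--Riemann relations that we need.

\begin{lemma}\label{lem:index}
Let $\xi$ be a biclosed $L^2$ form of degree two.
\begin{enumerate}
\item If $\xi$ takes values in the bundle attached to a subrepresentation of $\s\otimes\s$ without invariants, then $Q(\xi)\le0$.
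\item If $\xi$ is scalar and $\int\xi\wedge\omega=0$, then $Q(\xi)\le-\|\xi^{2,0}\|^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $f$ be a compactly supported section. Both $\DD'\DD''f$ and its image under $J$ are $\DD$ of compactly supported forms, while $\xi$ and $J\xi$ are closed. Hence $Q(\xi+\DD'\DD''f)=Q(\xi)$.

By the K\"ahler identities, the trace of $\DD'\DD''f$ against $\omega$ is a fixed nonzero multiple of $\DD^*\DD f$. By completeness, the sections $\DD^*\DD f$ are dense in the orthogonal complement of the flat $L^2$ sections. In both cases this complement contains the trace of $\xi$. So we can make $(\xi+\DD'\DD''f)_\omega$ arbitrarily small in $L^2$. In case (2) this does not change the $(2,0)$-part.
\end{proof}

The Hermitian form $\int b(\alpha\wedge J\alpha')\wedge\omega$ is positive definite on $\mathcal H$. Choose an orthonormal basis $\alpha_1,\dots,\alpha_m$, and set
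\[
\beta_i=J\alpha_i,\qquad k_{ij}=b(\alpha_i\wedge\beta_j),\qquad\eta=\sum_ik_{ii}.
\]
The $(1,1)$-part of $\eta$ is semipositive, and every $\alpha\in\mathcal H$ vanishes on its kernel.

\begin{proposition}\label{prop:rank-one}
The form $\eta$ has type $(1,1)$, and $\eta\wedge\eta=0$.
\end{proposition}
\begin{proof}
Let $\Pi=\sum_i\alpha_i\otimes\beta_i$, where we wedge the forms and tensor the coefficients. This is a biclosed $L^2$ form with values in $E\otimes E$. Let $\mathrm{sw}$ exchange the two tensor factors. Since $J\beta_i=-\alpha_i$, we have $J\Pi=\mathrm{sw}\,\Pi$ and $Jk_{ij}=k_{ji}$. Expanding gives
\begin{equation}\label{eq:first}
Q(\Pi)=-\sum_{i,j}Q(k_{ij}).
\end{equation}

Let $\Omega=\sum\ad e_a\otimes\ad e^a$, for $\kappa$-dual bases $e_a,e^a$ of $\s$, and put $\Theta=\mathrm{sw}\circ\Omega$. We have $b(\Omega(x\otimes y),x'\otimes y')=\kappa([x,x'],[y,y'])$. Therefore
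\begin{equation}\label{eq:second}
Q(\Theta\Pi,\Pi)=\int b(\Omega\Pi\wedge\Pi)=-\sum_{i,j}\int\kappa\big([\alpha_i\wedge\alpha_j]\wedge[\beta_i\wedge\beta_j]\big)=0 .
\end{equation}
The last equality follows from \eqref{eq:exact} and Stokes' theorem on a complete manifold.

The operator $\Theta$ is self-adjoint, commutes with $\sigma$, and equals $-1$ on the invariant line of $\s\otimes\s$. We claim that all its other eigenvalues are at least $-3/4$. On an irreducible constituent $V$, the operator $\Omega$ acts by $(c_V-2)/2$, where $c_V$ is the Casimir eigenvalue and $c_\s=1$. The largest value is $1/h^\vee\le1/2$, attained on the Cartan square; here $h^\vee$ is the dual Coxeter number. This proves the claim on $\Lambda^2\s$. If $V$ is nontrivial, its highest weight dominates the highest short root. The Casimir eigenvalue of that root is $1$ in the simply laced types, and is $\frac l{2l-1},\frac l{l+1},\frac23,\frac12$ in types $B_l,C_l,F_4,G_2$. So $c_V\geq1/2$, which proves the claim on $\operatorname{Sym}^2\s$.

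Decompose $\Pi$ into eigenvectors of $\Theta$. The invariant part contributes $Q(\eta)/n$ to $Q(\Pi)$. By Lemma \ref{lem:index}(1) each of the other parts contributes a non-positive amount; call their total $-u$. By \eqref{eq:second} and the claim,
\begin{equation}\label{eq:third}
Q(\eta)/n\le\tfrac34\,u .
\end{equation}

Write $k_{ij}=\delta_{ij}\eta/m+p_{ij}$. Then $\sum p_{ii}=0$ and $\int p_{ij}\wedge\omega=0$. So $\sum Q(k_{ij})=Q(\eta)/m-v$, where $v=-\sum Q(p_{ij})\geq0$ by Lemma \ref{lem:index}(2). Now \eqref{eq:first} reads
\[
u+v=\Big(\frac1n+\frac1m\Big)Q(\eta).
\]
In particular $Q(\eta)\geq0$. Since $m>3n$, we have $\frac34(\frac1n+\frac1m)<\frac1n$. Comparing with \eqref{eq:third} gives $Q(\eta)=0$, and hence $v=0$.

By Lemma \ref{lem:index}(2), $k_{ij}^{2,0}=\delta_{ij}\eta^{2,0}/m$ everywhere. At each point the matrix $(k^{2,0}_{ij})$ has rank at most $2n<m$, so $\eta^{2,0}=0$. As $J\eta=\eta$, also $\eta^{0,2}=0$. Thus $\eta$ is a semipositive $(1,1)$-form with $\int\eta\wedge\eta=Q(\eta)=0$.
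\end{proof}

\subsection{Algebraicity of the leaves}\label{subsec:leaves}

\begin{proof}[Proof of Proposition \ref{prop:unipotent}]
On $Y^\circ=\{\eta\neq0\}$, the kernel of the closed form $\eta$ defines a foliation by complex curves. Each $\alpha\in\mathcal H$ is closed and vanishes on the tangent spaces of the leaves. So it is invariant under parallel transport along the leaves.

\emph{Step 1: a transversal.} A nonzero $\alpha\in\mathcal H$ cannot be zero at all points of a real hypersurface. Indeed $\alpha$ is real-analytic, and its lowest-order Taylor term at a point is killed by $\partial$ and $\bar\partial$. The coefficients of that term are holomorphic or antiholomorphic polynomials, so they cannot all vanish on a real hyperplane.

For $y\in Y^\circ$ let $\phi(y)=\{\alpha\in\mathcal H\mid\alpha(y)=0\}$. This space is constant along leaves and has dimension at least $m-2n>0$. Where its dimension is minimal, $\phi$ is a real-analytic map to a Grassmannian. Its fibers contain no real hypersurface, so it has real rank two somewhere. Hence there is a small transverse disc $\Delta$ on which $\phi$ is injective. The leaves $\Lambda_y$ through the points $y\in\Delta$ are then distinct. On their union, $\eta$ is the pullback of $\eta|_\Delta$. So for measurable $\Delta'\subset\Delta$ and bounded $2$-forms $\zeta$,
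\begin{equation}\label{eq:fubini}
\int_{\bigcup_{y\in\Delta'}\Lambda_y}\eta\wedge\zeta=\int_{y\in\Delta'}\Big(\int_{\Lambda_y}\zeta\Big)\,\eta .
\end{equation}

\emph{Step 2: almost every $\Lambda_y$ is algebraic.} There are compactly supported smooth functions $\chi_j\colon Y^\circ\to[0,1]$, tending to $1$ pointwise, with
\[
\sum_j\int|d\chi_j|\,\eta\wedge\omega<\infty .
\]
To see this, take cutoffs on the complete manifold $Y$ with gradients tending to zero. Multiply them by $\psi(l\tr_\omega\eta)$, where $\psi$ vanishes near $0$ and equals $1$ on $[1,\infty)$. On a fixed compact set, the contribution of the second factor tends to zero as $l\to\infty$, by dominated convergence.

By \eqref{eq:fubini}, almost every $\Lambda_y$ has finite area and satisfies $\int_{\Lambda_y}|d\chi_j|\,\omega\to0$. Such a leaf meets each compact flow box in finitely many plaques, so it is closed in $Y^\circ$. Stokes' theorem with the cutoffs $\chi_j$ shows that integration over $\Lambda_y$ is a closed positive current on $\overline Y$. By Siu's theorem \cite{Siu}, the points where its Lelong number is at least $1$ form an analytic set. So $\Lambda_y$ lies in an irreducible algebraic curve $\overline\Lambda_y\subset\overline Y$. By the support theorem, the current is integration over $\overline\Lambda_y$. In particular these curves are distinct.

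\emph{Step 3: the curves form a pencil.} Choose $\Delta'$ of positive measure on which the class $c\in H^2(\overline Y)$ of $\overline\Lambda_y$ is constant. Let $\eta'$ be $\eta$ times the indicator function of $\bigcup_{y\in\Delta'}\Lambda_y$. By \eqref{eq:fubini}, $\eta'$ is a closed $L^2$ form which represents a positive multiple of $c$ as a current on $\overline Y$. The $L^2$ cohomology of $(Y,\omega)$ is $H^*(\overline Y)$ \cite{CKS}. So $\eta'$ differs from a smooth closed form on $\overline Y$ by the differential of an $L^2$ form. Therefore $c^2$ is a multiple of $\int\eta'\wedge\eta'=0$.

We thus have uncountably many disjoint irreducible curves in one class. They are fibers of a morphism from $\overline Y$ onto a curve, with connected fibers.

Every $\alpha\in\mathcal H$ kills vertical vectors on a set of positive measure, and hence everywhere, by analyticity. Contracting a nonzero $\alpha$ with a tangent vector to the base gives a nonzero flat section of $E$ along a general fiber $F\subset Y$. The image of $\pi_1(F)$ is normal in $\pi_1(Y)$, and $\s_\rho$ is irreducible. So $\pi_1(F)$ acts trivially on $\s$.
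\end{proof}

\subsection{Arbitrary boundary eigenvalues}
An orbicurve with a dense representation is hyperbolic. Up to isomorphism there are only finitely many surjections from $Y$ to hyperbolic orbicurves \cite[Proposition 2.8]{CS}. So the dense representations which do not factor through an orbicurve form an open subset $\mathcal U$ of $\Hom(\pi_1(Y),\Aut(\s))$, defined over $\Qbar$.

\begin{proof}[Proof of Theorem \ref{thm:factor}]
\emph{Case 1: the peripheral eigenvalues on $R$ are roots of unity.} Suppose that $R$ meets $\mathcal U$. By Selberg's lemma there is a finite Galois \'etale cover $Y'\to Y$ on which one member of $R$ has neat image contained in $\Aut(\s)^\circ$. All members of $R$ then restrict to representations into $\Aut(\s)^\circ$ with unipotent peripheral monodromy. At a general $\rho\in R$, the tangent space spans a subspace of $H^1(Y,\s_\rho)\subset H^1(Y',\s_\rho)$ of dimension at least $\dim R-n>3n$. By Proposition \ref{prop:unipotent}, $\rho|_{Y'}$ factors through a fibration $Y'\to B'$.

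A curve in $Y'$ which dominates $B'$ has infinite monodromy. So the deck transformations permute the general fibers, and the fibration descends to $Y$. The monodromy of a general fiber in $Y$ is a finite normal subgroup of $\rho(\pi_1(Y))$. It centralizes $\Aut(\s)^\circ$, so it is trivial. This contradicts $\rho\in\mathcal U$.

\emph{Case 2: the general case.} Let $e\colon\mathcal U\to\mathbb A^{nr}$ record the characteristic polynomials of the $\gamma_i$. Let $\mathcal V\subset\mathcal U$ be the closed set where the fibers of $e$ have local dimension greater than $4n$. We must show that $\mathcal V$ is empty. Let $\mathcal E\subset\mathbb G_m^{nr}$ be the constructible set of ordered lists of eigenvalues of points of $\mathcal V$. By Case 1, $\mathcal E$ contains no torsion point.

Suppose that $\rho\in\mathcal V(\Qbar)$, with eigenvalues $\lambda\in\mathcal E$. For a suitable $\ell$-adic place, $\rho$ is bounded, so it extends to the profinite completion $\widehat\pi_1(Y)$. Choose a finitely generated field over which $\overline Y$, the $D_i$, a base point, and the finitely many maps to hyperbolic orbicurves are defined. Its Galois group acts on $\widehat\pi_1(Y)$ and preserves the kernels of these maps. An element $g$ sends $\gamma_i$ to a conjugate of $\gamma_i^{\chi(g)}$, where $\chi$ is the cyclotomic character. In particular $\rho\circ g\in\mathcal U(\Qbar_\ell)$.

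Deformations of $\rho$ over Artin local $\Qbar_\ell$-algebras are bounded, so they too extend to $\widehat\pi_1(Y)$. The characteristic polynomials of $\gamma_i$ and $\gamma_i^{\chi(g)}$ determine each other. So $g$ identifies the completed local rings of the fibers of $e$ at $\rho$ and at $\rho\circ g$. Hence $\rho\circ g\in\mathcal V$, and $\lambda^{\chi(g)}\in\mathcal E$.

The image of $\chi$ is open. So there is $q\geq1$ with $\lambda^{1+jq}\in\mathcal E$ for all $j\in\mathbb Z$. After replacing $q$ by a multiple, the powers of $\lambda^q$ are Zariski dense in a subtorus $T$. Then $\mathcal E$ contains a dense open subset of $\lambda T$. Since $\lambda^q\in T$, torsion points are dense in $\lambda T$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

If $\dim Y>2$, a general surface section has the same fundamental group and the same meridians. So we assume $\dim Y\le2$.

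\subsection{Simple factors}

\begin{proposition}\label{prop:simple}
Let $R\subset\Hom(\pi_1(Y),\Aut(\s))_{\Qbar}$ be a maximal isospectral subvariety which contains a dense representation, and whose peripheral eigenvalues are algebraic units. If $\dim R>6n^3$, then for some number field $K$ the representations with values in $\Ad\Sh(\OO_K)$ are Zariski dense in $R$.
\end{proposition}
\begin{proof}
Let $\rho\in R(\CC)$ be generic over $\Qbar$. We can write $\rho=f^*\tau$ for a map $f\colon Y\to\mathcal B$ to an orbicurve. This is trivial if $Y$ is a curve, and is Theorem \ref{thm:factor} otherwise. Let $\Sigma'$ be the complement of the orbifold points.

Resolve $f$ on a compactification of $Y$. One sees that each peripheral element of $Y$ maps to a power of a loop around a puncture of $\Sigma'$, or to the identity. Conversely, such a loop either has finite order in $\pi_1(\mathcal B)$ or has a nonzero power which is the image of a peripheral element. So $\tau$ has unit eigenvalues at the punctures.

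The variety $R_\tau$ of Theorem \ref{thm:curves} consists of representations of $\pi_1(\mathcal B)$, and $f^*R_\tau$ is isospectral. It is defined over $\Qbar$ and contains $\rho$. By maximality its closure is $R$. Thus $\dim R_\tau>6n^3$, and Theorem \ref{thm:curves} applies.
\end{proof}

\subsection{The proof}
Call a representation over $\Qbar$ \emph{$\nu$-integral} if its image is bounded at every finite place not dividing $\nu$. For a closed embedding $G\subset\GL_N$, the map $X_G(Y)\to X_{\GL_N}(Y)$ is finite over $\mathbb Z$ \cite[Theorem 1.1]{Cot}. So a $\nu$-integral representation into $G(L)$ gives an $\OO_L[1/\nu]$-point of $X_G(Y)$. Conversely, a semisimple representation lying over a $\Zbar[1/\nu]$-point has integral traces away from $\nu$, and hence is $\nu$-integral.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\Gamma=\pi_1(Y)$. Let $\rho$ be a semisimple complex representation lying over the generic point of $Z$, and let $H$ be the Zariski closure of its image. It is reductive, so after conjugation it is defined over $\Qbar$. Let $R\subset\Hom(\Gamma,H)_{\Qbar}$ be a maximal isospectral subvariety containing $\rho$. The map $R\git H^\circ\to X_{G,\underline C}(Y)_{\Qbar}$ is finite \cite{Vin}. Its image is irreducible and contains $Z$, so it equals $Z$.

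\emph{Step 1: splitting $R$.} Let $H_0=H/[H^\circ,H^\circ]$, and let $T$ be its identity component, a torus. Group the simple ideals of $\operatorname{Lie}H$ into $H$-orbits, with sums $\mathfrak h_i\cong\s_i^{d_i}$. The homomorphism
\[
H\to H'=H_0\times\prod_i\Aut(\mathfrak h_i)
\]
is finite \'etale onto an open subgroup. So $\Hom(\Gamma,H)\to\Hom(\Gamma,H')$ is finite \'etale. It maps $R$ onto a maximal isospectral subvariety, which is a product $R_T\times\prod R_i'$.

The factor $R_T$ is an orbit of a subtorus $A$ of the diagonalizable group $Z^1(\Gamma,T)$. Indeed, the eigenvalues of $\gamma_j$ are locally constant exactly when the image of a power of $\gamma_j$ that lands in $T$ is locally constant.

Let $Y_i\to Y$ be the finite \'etale cover given by the stabilizer of $\s_i$. By Shapiro's lemma, $R_i'$ is the product of a component of $\Aut(\s_i)^{d_i-1}$ and a maximal isospectral subvariety $R_i\subset\Hom(\pi_1(Y_i),\Aut(\s_i))$. The variety $R_i$ contains a dense representation. Its peripheral eigenvalues are units, because $\underline C$ is integral and $\s_i\subset\operatorname{Lie}G$. We obtain finite surjections
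\begin{equation}\label{eq:isogeny}
Z\longleftarrow R\git H^\circ\longrightarrow (R_T\git T)\times\prod_iR_i\git S_i .
\end{equation}

\emph{Step 2: integral points.} Put $n_i=\dim\s_i$, and call $i$ \emph{small} if $\dim R_i\le6n_i^3$. In the situation of (2), lift the given point of $Z$ to a semisimple $\rho_0\in R(\Qbar)$. It is $\nu$-integral. For a large number field $K$, let $\mathcal P\subset R_T\times\prod R'_i$ be the set of points whose coordinates are as follows:
\begin{itemize}
\item in $R_T$, a translate of the coordinate of $\rho_0$ by $A(\OO_K)$;
\item in $R_i$ for small $i$, the coordinate of $\rho_0$;
\item in $R_i$ for the other $i$, any representation with values in $\Ad\Sh_i(\OO_K)$;
\item in $\Aut(\s_i)^{d_i-1}$, a fixed integral point of the relevant component.
\end{itemize}
These representations are $\nu$-integral. By Proposition \ref{prop:simple}, the closure of the image of $\mathcal P$ on the right of \eqref{eq:isogeny} has codimension at most
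\[
\sum_{i\text{ small}}6n_i^3\le6(\dim G)^3 .
\]

All members of $\mathcal P$ take values in $H'(\OO_K[1/\nu'])$, for one integer $\nu'$ and one model of $H'$. By the Chevalley--Weil theorem for $H\to H'$, their lifts to $R$ are defined over a single number field $L$. The lifts are $\nu$-integral, since $H\to H'$ is finite. By \eqref{eq:isogeny}, the closure of their images in $Z$ has dimension at least $\dim Z-c(G)$. This proves (2).

In the situation of (1), $H_0$ is finite and there is a single index $i$. It is not small, because $\dim R_i\geq\dim Z>c(G)$. So $\rho_0$ is not needed to define $\mathcal P$, we may take $\nu=1$, and the codimension is zero.
\end{proof}

\begin{remark}
Let $G=\SL_d$, let $\underline C$ be quasi-unipotent, and suppose that $Z$ has generic monodromy group $G$. Granting the main theorem of the preprint \cite{OAI}, the hypothesis in Theorem \ref{thm:main}(1) can be weakened to $\dim Z>3\dim G$. Indeed, by Theorem \ref{thm:factor}, the generic member of $Z$ has the form $f^*\tau\otimes\epsilon$ on a dense open subset of $Y$. Here $\tau$ is an $\SL_d$-local system with quasi-unipotent local monodromy on an affine curve, and $\epsilon$ is a character with values in $\mu_d$. Varying $\tau$ with fixed local conjugacy classes dominates $Z$ and preserves integrality. We do not use \cite{OAI} elsewhere.
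\end{remark}

\begin{remark}\label{rem:left}
What remains of Conjecture \ref{conj} concerns the small factors in \eqref{eq:isogeny}. These include isolated points. They also include the character varieties of triangle groups, which have no essential simple closed curve to twist along. We have not optimized $c(G)$, but the method of \S\ref{sec:dynamics} cannot treat these cases.
\end{remark}

\begin{thebibliography}{Moc07}

\bibitem[BB26]{BB} O.~Becker and E.~Breuillard, \emph{Uniform expansion in finite groups of Lie type}, arXiv:2608.00755.

\bibitem[CDY22]{CDY} B.~Cadorel, Y.~Deng and K.~Yamanoi, \emph{Hyperbolicity and fundamental groups of complex quasi-projective varieties}, arXiv:2212.12225.

\bibitem[Cam11]{Cam} F.~Campana, \emph{Orbifoldes g\'eom\'etriques sp\'eciales et classification bim\'eromorphe des vari\'et\'es k\"ahl\'eriennes compactes}, J. Inst. Math. Jussieu 10 (2011).

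\bibitem[CKO03]{CKO} F.~Catanese, J.~Keum and K.~Oguiso, \emph{Some remarks on the universal cover of an open K3 surface}, Math. Ann. 325 (2003).

\bibitem[CKS87]{CKS} E.~Cattani, A.~Kaplan and W.~Schmid, \emph{$L^2$ and intersection cohomologies for a polarizable variation of Hodge structure}, Invent. Math. 87 (1987).

\bibitem[CL25]{CL} S.~Coccia and D.~Litt, \emph{Density of integral points in the Betti moduli of quasi-projective varieties}, arXiv preprint, 2025.

\bibitem[CS08]{CS} K.~Corlette and C.~Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008).

\bibitem[Cot24]{Cot} S.~Cotner, \emph{Morphisms of character varieties}, Int. Math. Res. Not. (2024), no.~16.

\bibitem[dJE24]{dJE} J.~de Jong and H.~Esnault, \emph{Integrality of the Betti moduli space}, Trans. Amer. Math. Soc. 377 (2024).

\bibitem[EG18]{EG} H.~Esnault and M.~Groechenig, \emph{Cohomologically rigid local systems and integrality}, Selecta Math. 24 (2018).

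\bibitem[EK23]{EK} H.~Esnault and M.~Kerz, \emph{Local systems with quasi-unipotent monodromy at infinity are dense}, Israel J. Math. 257 (2023).

\bibitem[Gol84]{Gol84} W.~Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).

\bibitem[Gol86]{Gol86} W.~Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of surface group representations}, Invent. Math. 85 (1986).

\bibitem[GM88]{GM} W.~Goldman and J.~Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988).

\bibitem[JZ97]{JZ} J.~Jost and K.~Zuo, \emph{Harmonic maps of infinite energy and rigidity results for representations of fundamental groups of quasiprojective varieties}, J. Differential Geom. 47 (1997).

\bibitem[Kat94]{Kat} L.~Katzarkov, \emph{Factorization theorems for the representations of the fundamental groups of quasiprojective varieties and some applications}, arXiv:alg-geom/9402012.

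\bibitem[KP22]{KP} C.~Klevdal and S.~Patrikis, \emph{$G$-cohomologically rigid local systems are integral}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem[LL26]{LL} Y.~H.~J.~Lam and D.~Litt, \emph{$p$-Curvature and non-abelian cohomology}, arXiv:2601.07933.

\bibitem[LPT16]{LPT} F.~Loray, J.~V.~Pereira and F.~Touzet, \emph{Representations of quasi-projective groups, flat connections and transversely projective foliations}, J. \'Ec. polytech. Math. 3 (2016).

\bibitem[Moc02]{Moc02} T.~Mochizuki, \emph{Asymptotic behaviour of tame nilpotent harmonic bundles with trivial parabolic structure}, J. Differential Geom. 62 (2002).

\bibitem[Moc07]{Moc07} T.~Mochizuki, \emph{Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules}, Mem. Amer. Math. Soc. 185 (2007).

\bibitem[MB89]{MB} L.~Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem I}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

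\bibitem[OAI26]{OAI} OpenAI, \emph{Integral points on character varieties of curves}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[Rum86]{Rum} R.~Rumely, \emph{Arithmetic over the ring of all algebraic integers}, J. Reine Angew. Math. 368 (1986).

\bibitem[Sim92]{Sim} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem[Siu74]{Siu} Y.-T.~Siu, \emph{Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. 27 (1974).

\bibitem[Vin96]{Vin} E.~B.~Vinberg, \emph{On invariants of a set of matrices}, J. Lie Theory 6 (1996).

\bibitem[Zuo96]{Zuo} K.~Zuo, \emph{Kodaira dimension and Chern hyperbolicity of the Shafarevich maps for representations of $\pi_1$ of compact K\"ahler manifolds}, J. Reine Angew. Math. 472 (1996).

\end{thebibliography}

\end{document}
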